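# Quillen's conjecture via the affine Grassmannian

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a regular local ring $R$ and a regular parameter $f$, Quillen's conjecture predicts that every finite projective $R[\frac1f]$-module is free. We prove this for all regular local rings, including the ramified ones, and we allow $f$ to be a product of several members of a regular system of parameters. In particular, vector bundles over $A(\!(t)\!)$ are trivial for every regular local $A$, and the Bass–Quillen conjecture holds for every regular ring. We deduce this from a vanishing theorem in algebraic cobordism, which we bring back to bundles of a fixed rank using the affine Grassmannian.

A torsor under a split reductive group over $A[\![t]\!]$ is trivial as soon as it is trivial over $A(\!(t)\!)$. This is the content of Česnavičius' theorem that the affine Grassmannian is a presheaf quotient [Čes24]. The complementary problem, whether a bundle on the complement of a divisor extends across it, requires regularity. For vector bundles it goes back to Quillen [Qui76], and this article settles it.

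**Theorem 1.** *Let $R$ be a regular local ring, let $f_1,\dots,f_s$ be part of a regular system of parameters, and set $f=f_1\cdots f_s$. Every finite projective $R[\frac1f]$-module is free.*

Quillen's conjecture is the case $s=1$, and the general question is due to Rao [Rao85]. For $s=1$, the result was known in dimension $\le3$ by Gabber [Gab81], for rings containing a field by Bhatwadekar–Rao [BR83] and Popescu, and in various unramified cases, see the survey [Čes22]. Li [Li26] recently settled dimension $4$. The earlier arguments in arbitrary dimension use presentation lemmas of the kind that prove Gersten's conjecture, and for ramified rings Gersten injectivity can fail [Fel26].

We show that unimodular rows over $R[\frac1f]$ are completable. In §1 we prove that the relevant classes vanish in algebraic cobordism. In §§2–3 we compare $\mathbb A^r\setminus0$ with the motivic sphere spectrum over $\mathbb Z_{(p)}$. In §4 we treat the part of the sphere spectrum that cobordism does not see, and in §5 we conclude.

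**2. Conventions.** We fix a prime $p$ and set $O=\mathbb Z_{(p)}$. A scheme $U=\operatorname{Spec}R[\frac1f]$, with $R$ and $f$ as in Theorem 1 and $s\ge0$, is *admissible* if $R$ is essentially of finite type over $O$ and $R[\frac1f]$ is a localization of a smooth $O$-algebra. The ring $R$ itself may be ramified.

We use the stable motivic category $\mathrm{SH}$ with its six functors, localization, and continuity [CD19], and write $\mathbb S$ for the sphere spectrum. Algebraic cobordism $\mathrm{MGL}$ has Chern classes and pushforwards along projective local complete intersection (lci) morphisms, with the projection formula and transverse base change [Dég18].

Let $\partial\subset\mathbb A^n$ be cut out by $\tau=\prod t_i(1-t_i)$. Let $T_0\subset T$ be a closed, possibly empty, subscheme. Let $v$ be a row of $r$ functions on $T\times\mathbb A^n$ whose zero locus misses $T\times\partial$ and $T_0\times\mathbb A^n$. Pulling back the Thom class of $0\in\mathbb A^r$ gives a class
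$$\langle v\rangle\in \mathbb S^{2r,r}(T\times\mathbb A^n,\ T\times\partial\cup T_0\times\mathbb A^n)\cong\mathbb S^{2r-n,r}(T,T_0).$$
By a linear homotopy, adding to $v$ a row that vanishes on $T\times\partial\cup T_0\times\mathbb A^n$ does not change $\langle v\rangle$.

## 1. Complete intersection models and a vanishing in cobordism

The aim of this section is Theorem 6. In place of resolution of singularities we use the following proposition, whose proof combines MacLane's expansions in key polynomials [Mac36] with Tevelev's tropical compactifications [Tev07].

**Proposition 3.** *Let $K$ be a finitely generated field of characteristic $0$. Given finitely many $K$-points of projective spaces, there is an integral projective $O$-scheme $Y$ with function field $K$ whose local rings are complete intersections and to which these points extend as morphisms.*

*Proof.* Write $K=K_d[x_{d+1}]/(q)$, where $K_l=\mathbb Q(x_1,\dots,x_l)$ and $q$ is monic and irreducible. If $\deg q=1$, ignore $x_{d+1}$ and $q$ below. For a monic nonconstant $\psi\in K_{l-1}[x_l]$, every $\phi\in K_{l-1}[x_l]$ has a unique expansion $\phi=\sum a_i\psi^i$ with $\deg a_i<\deg\psi$.

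We choose finite sets $\Phi_l\ni x_l$ of monic nonconstant polynomials in $K_{l-1}[x_l]$, of degree $<\deg q$ when $l=d+1$, with the following two properties. A *monomial* will mean a Laurent monomial times a unit of $O$.

- The nonzero coordinates of the given points are monomials in $p$ and the elements of $\Phi=\bigsqcup\Phi_l$.
- Suppose that $\psi,\phi\in\Phi_l$ with $\deg\psi\le\deg\phi$, or that $\psi\in\Phi_{d+1}$ and $\phi=q$. Then each nonzero $a_i$ is a monomial in $p$ and $\Phi_1,\dots,\Phi_{l-1}$, times either $1$ or an element of $\Phi_l$ of degree $<\deg\psi$.

Such sets exist by descending induction on $l$ and, for fixed $l$, on the degree.

Order $\Phi$ by $l$ and then by degree, with $x_l$ first in $\Phi_l$. Let $\mathbb T$ be the $O$-torus with coordinates $z_p$ and $(z_\phi)_{\phi\in\Phi}$. The expansions give Laurent polynomials
$$F_{\phi,\psi}=z_\phi-\textstyle\sum_i m_iz_\psi^i\quad(\psi<\phi\text{ in }\Phi_l),\qquad F_{q,\psi}=\sum_i m_iz_\psi^i,$$
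where the $m_i$ are monomials in $z_p$ and the variables preceding $z_\psi$. Choose one $\psi$ for each $\phi\notin\{x_1,\dots,x_{d+1}\}$ and one for $q$. By successive elimination of variables, these equations and $z_p-p$ cut out an integral subscheme $Y^\circ\subset\mathbb T$. It has function field $K$ and does not depend on the choices.

*Claim.* For every weight $w$ on the variables, the choices can be made so that the $w$-initial form of each equation is a nonzerodivisor modulo the preceding initial forms.

The initial form of $z_p-p$ is a nonzerodivisor in $O[z_p^{\pm1}]$. We adjoin the other variables in order, and write $\Lambda$ for the current quotient ring. While treating $\Phi_l$, we maintain a $\psi\in\Phi_l$ such that $\Lambda$ is a localization of a polynomial ring $D[z_\psi]$ and the variables preceding $z_\psi$ are units of $D$. At first $\psi=x_l$.

For the next $\phi$ we use $F_{\phi,\psi}$. The initial form $g$ of $\sum m_iz_\psi^i$ is a polynomial in $z_\psi$ with a unit coefficient, so it is a nonzerodivisor in $\Lambda$. The initial form of $F_{\phi,\psi}$ is $z_\phi$, or $z_\phi-g$, or $-g$. Each is a nonzerodivisor in $\Lambda[z_\phi^{\pm1}]$, and the respective quotients are
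$$0,\qquad\Lambda[\tfrac1g],\qquad(\Lambda/g)[z_\phi^{\pm1}].$$
In the first two cases we keep $\psi$, and in the third we replace it by $\phi$. At the end we use $F_{q,\psi}$, whose initial form is a nonzerodivisor for the same reason as $g$. This proves the claim.

Take a smooth projective fan that refines the hyperplanes comparing any two monomials in $z_p-p$, in the $F$'s, and in the given points. Let $Y$ be the closure of $Y^\circ$ in the associated toric $O$-scheme. The given points extend to $Y$.

Let $y\in Y$ lie in the orbit of a cone $\sigma$, and let $y_1,\dots,y_e$ be the toric coordinates that cut out this orbit. Apply the claim to a $w$ in the relative interior of $\sigma$, and divide each chosen equation by a character of least weight in it. The resulting functions are regular at $y$, and their restrictions to the orbit pull back to $\mathbb T$ as unit multiples of the initial forms. Thus $y_1,\dots,y_e$ followed by these functions is a regular sequence at $y$. After permuting it, we see that the functions cut out a complete intersection on which $y_1\cdots y_e$ is a nonzerodivisor. This complete intersection is therefore $Y$ near $y$. ∎

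**Lemma 4.** *Let $V$ be a Noetherian scheme of dimension $\le d$ and let $C\in\mathrm{SH}(V)$ be compact. If maps $a_i\colon C\to C\otimes\mathcal F_i$ for $0\le i\le d$ vanish at every point of $V$, then their composite $C\to C\otimes\mathcal F_0\otimes\dots\otimes\mathcal F_d$ vanishes. In particular, if $V$ is regular and connected, an element of $\mathrm{MGL}^{0,0}(V)$ whose image in $K_0(V)$ has rank $1$ is a unit.*

*Proof.* By continuity, $a_0$ vanishes on a dense open, so it factors through the restriction of $C$ to the closed complement. There the composite of the other maps vanishes by induction on $d$. For the last assertion, the rank identifies $\mathrm{MGL}^{0,0}$ of a field with $\mathbb Z$, see [Hoy15, §3]. ∎

The next lemma adapts the moving argument of Levine–Morel and Panin–Pimenov [PP16], in the form used by Tursunbaev [Tur26, Lemma 2.1]. Extending the normal bundle by means of a Grassmannian is a device of Kollár–Voisin [KV24].

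**Lemma 5.** *Let $S$ be projective over a Noetherian local ring with infinite residue field $k$. A projective lci morphism $W\to S$ of constant virtual codimension $>\dim S_k$ has class $0$ in $\mathrm{MGL}^{*,*}(S)$.*

*Proof.* We induct on $\dim W_k$, for all $S$ at once. If $W_k$ is empty, then so is $W$.

Embed $W$ in some $\mathbb P^N_S$. A twist of the normal bundle is pulled back from a Grassmannian. Let $M$ be the product of $\mathbb P^N_S$ with this Grassmannian. The regular immersion $\iota\colon W\to M$ has codimension $c>\dim M_k$, and its normal bundle $\mathcal V$ is an extension of two bundles restricted from $M$. It suffices to show that $\iota_*1=0$.

Choose a very ample $L$ on $M$ with $I_W\otimes L$ globally generated. Let $B$ be the blowup of $M$ along $W$, with exceptional divisor $E$. Set $\ell=c_1(L)$, $e=c_1(\mathcal O(E))$, and $x=c_1(L(-E))$.

A general choice of $c$ sections of $L$ has no common zero on $M_k$, hence none on $M$, so $\ell^c=0$. The bundle $L(-E)$ is globally generated and $\dim B_k\le\dim W_k+c-1$. Since $k$ is infinite, we may choose $c$ successive sections of $L(-E)$, each avoiding the associated points of the preceding zero scheme and the generic points of its closed fiber. They cut out an lci $W'\to M$ of virtual codimension $c$ with $\dim W'_k<\dim W_k$. By induction, $x^c$ pushes forward to $0$ on $M$.

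By the formal group law, $\ell-x=eu$ for a power series $u$ in $x$ and $\ell$ with constant term $1$. Hence
$$x^c=x^c-\ell^c=-e\,u\textstyle\sum_{a=0}^{c-1}x^a\ell^{c-1-a}.$$
It follows that $\iota_*\gamma=0$, where $\gamma$ is the pushforward of $u\sum x^a\ell^{c-1-a}$ along the projective bundle $E\to W$.

By the universal case on a Grassmannian, $\gamma$ is a polynomial in $\ell$ and the Chern classes of $\mathcal V^\vee\otimes L$. Its constant term is the pushforward of a point of $\mathbb P^{c-1}$, which is $1$. These Chern classes are restrictions of nilpotent classes on $M$, so $\gamma$ is the restriction of a unit. The projection formula gives $\iota_*1=0$. ∎

**Theorem 6.** *Let $U$ be admissible, and let $v$ be a row of length $r>n$ on $U\times\mathbb A^n$ that is unimodular on $U\times\partial$. Then $\langle v\rangle$ vanishes in $\mathrm{MGL}^{2r-n,r}(U)$.*

*Proof.* We first compactify. On $(\mathbb P^1_R)^n$, consider the *faces* $\{t_i=0\}$ and $\{t_i=1\}$ and the divisor $\Delta=\operatorname{div}(f)+\sum\{t_i=\infty\}$, whose complement is $U\times\mathbb A^n$. Together they have simple normal crossings. Write
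$$1=\textstyle\sum v_iw_i+\tau g\tag{6.1}$$
with $w_i$ and $g$ having poles bounded by $m\Delta$.

Consider blowing up the intersection of a face $D$ with a component $\delta$ of $\Delta$, and replacing the faces by their strict transforms and $\Delta$ by its pullback. This preserves regularity and normal crossings.

It also preserves the $R$-flatness of the total space and of every intersection of faces. Indeed, an intersection contained in $D$ is unchanged. Over any other intersection, including the total space, the blowup is cut out in a $\mathbb P^1$-bundle by an equation $xs=ys'$. Here $x$ is an equation of $D$, so it is a fiberwise nonzerodivisor.

Near the strict transform $\widetilde D$, the pullback of $D$ is the sum of $\widetilde D$ and the pullback of $\delta$. By repeating the operation we obtain a regular, flat, projective $R$-scheme $P\supset U\times\mathbb A^n$ such that, for every original face $D$,
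$$(\text{pullback of }D)\ \ge\ \widetilde D+(m+2)\Delta\qquad\text{near }\widetilde D.$$
Let $\bar\partial$ be the union of the $\widetilde D$. Since $\operatorname{div}\tau\ge D-2\Delta$, the functions $\tau w_i$ and $\tau g$ are regular near $\bar\partial$ and vanish on it.

Proposition 3, applied to a projective $O$-model of $P$ and to the point $[\tau:v_1:\dots:v_r]$, gives a projective birational $\pi\colon Y\to P$ and a morphism $\bar v\colon Y\to\mathbb P^r$. The local rings of $Y$ are complete intersections and $P$ is regular, so $\pi$ is an lci morphism. By (6.1),
$$1=\textstyle\sum(v_i/\tau)(\tau w_i)+\tau g,$$
so the $v_i/\tau$ cannot all be regular at a point above $\bar\partial$. In other words, $\bar v^{-1}(\mathbb A^r)$ misses $\pi^{-1}(\bar\partial)$.

Suppose that the residue field of $R$ is infinite. By avoiding associated points, choose $a\in R^r$ so that the $v_i/\tau-a_i$ form a regular sequence along $W=\bar v^{-1}([1:a])$. Then $W\to P$ is projective and lci of virtual codimension $r$, and its image misses $\bar\partial$.

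Let $S$ consist of two copies of $P$ glued along $\bar\partial$, and map $W$ to the first copy. The closed fiber of $S$ has dimension $n<r$, so $[W]=0$ on $S$ by Lemma 5. Since $S$ retracts onto the second copy, $\mathrm{MGL}^{*,*}(P,\bar\partial)$ injects into $\mathrm{MGL}^{*,*}(S)$. Thus the relative class of $W$ vanishes. By the projection formula, its restriction to $(U\times\mathbb A^n,U\times\partial)$ is
$$\pi_*(1)\cdot\langle v-\tau a\rangle=\pi_*(1)\cdot\langle v\rangle.$$
As $\pi$ is birational, $\pi_*(1)$ is a unit by Lemma 4, so $\langle v\rangle=0$.

If the residue field is finite, we base change $\pi$ to an infinite tower of local finite étale extensions of $R$ of $l$-power degree, for $l=2$ and $l=3$. By continuity and transfer, $\langle v\rangle$ is killed by two elements of $\mathrm{MGL}^{0,0}(U)$ of coprime ranks. Lemma 4 again gives $\langle v\rangle=0$. ∎

## 2. Motivic spheres over a discrete valuation ring

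In this section we resolve $\mathbb A^r\setminus0$ by infinite loop spaces built from spheres, see Proposition 11. Over fields, cellular estimates of this kind were introduced by Asok–Bachmann–Hopkins [ABH23].

**7. Motivic spaces and $S^1$-spectra.** These are the $\mathbb A^1$-invariant Nisnevich sheaves of pointed spaces, respectively of spectra, on smooth $O$-schemes. A sheaf is *$c$-connective* if its homotopy sheaves vanish in degrees $<c$. Its sections over a scheme of dimension $d$ are then $(c-d)$-connective.

We write $\Sigma^\infty$ for the $\mathbb A^1$-localized $S^1$-suspension spectrum and $\Omega$ for pointed maps from $\mathbb G_m$. We set $\mathbf G^q=\Sigma^\infty\mathbb G_m^{\wedge q}$. Let $\mathcal N_c$ be the closure of the $\Sigma^\infty T_+[c]$, for smooth $T$, under colimits and extensions. It contains the localization of every $c$-connective sheaf of spectra.

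Let $i$ and $j$ be the closed and the generic point of $\operatorname{Spec}O$. We use the localization theorem [MV99] and the following theorems of Morel over $\mathbb Q$ and $\mathbb F_p$, see [Mor05], [Mor12], and [HK20].

- Objects of $\mathcal N_c$ are $c$-connective.
- The homotopy sheaves of $S^1$-spectra, and the abelian homotopy sheaves of motivic spaces in positive degrees, are strictly $\mathbb A^1$-invariant.
- The functor $\Omega$ preserves the connectivity of $S^1$-spectra and of connected motivic spaces.
- For $q\ge1$, the endomorphism ring of $\mathbf G^q$ is the Grothendieck–Witt ring, compatibly in $q$.

Part (b) below is a form of the shifted connectivity theorem of Schmidt–Strunk [SS18].

**Lemma 8.**

(a) *The functor $j_*$ preserves $c$-connectivity of $S^1$-spectra, and of motivic spaces if $c\ge2$.*

(b) *For $E\in\mathcal N_c$ and $m\ge0$, both $\Omega^mE$ and $(\Omega^mE)(O)$ are $(c-1)$-connective.*

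(c) *If a motivic space $\mathcal Y$ is $c$-connective with $c\ge2$, then $\Omega\mathcal Y$ is $(c-1)$-connective.*

(d) *If a motivic space $\mathcal Y$ is connected with abelian $\pi_1$ and $\Sigma^\infty\mathcal Y\in\mathcal N_c$, then $\mathcal Y$ is $(c-1)$-connective.*

*Proof.* (a) Let $T$ be the Henselization of a smooth $O$-scheme at a point of characteristic $p$, and let $M$ be strictly $\mathbb A^1$-invariant. We need to show that $H^a(T_{\mathbb Q},M)=0$ for $a>0$.

Since $\mathbb F_p$ is perfect, $T$ is the Henselization at the origin of an affine space over an ind-smooth discrete valuation ring over $O$. A given class is supported on some $V(g)$ with $p\nmid g$. After a substitution $x_l\mapsto x_l+x_1^{N_l}$ for $l>1$, the function $g$ is nonzero on the $x_1$-axis of the special fiber. Then $V(g)$ is finite over the Henselization $T'$ in the other variables, and is closed in $\mathbb A^1_{T'}$.

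By excision, the class comes from a class on $\mathbb P^1_{T'_{\mathbb Q}}$ that vanishes at $\infty$. By homotopy invariance it vanishes at $0$, hence on $\mathbb A^1_{T'_{\mathbb Q}}$, hence on $T_{\mathbb Q}$.

(b) Consider the triangle $i_*i^!E\to E\to j_*j^*E$. By (a), its last term is $c$-connective. Applying $i^*$ shows that $i^!E$ is $(c-1)$-connective. Now use that $\Omega$ commutes with $i_*$ and $j_*$, and that $i_*$ commutes with homotopy sheaves.

(c) By localization, the fiber of $\mathcal Y\to j_*j^*\mathcal Y$ is $i_*\mathcal F$ for a motivic space $\mathcal F$ over $\mathbb F_p$. By (a), $\mathcal F$ is $(c-1)$-connective. We conclude as in (b).

(d) We may assume that $c\ge3$. A lowest nonzero homotopy sheaf $M$ of $j^*\mathcal Y$, in degree $a$, gives a nonzero map $j^*\Sigma^\infty\mathcal Y\to HM[a]$. Thus $j^*\mathcal Y$ is $c$-connective.

With $\mathcal F$ as in (c), we get $\pi_a\mathcal Y\cong i_*\pi_a\mathcal F$ for $a\le c-2$. A lowest nonzero such sheaf would give a nonzero map $\Sigma^\infty\mathcal Y\to i_*H(\pi_a\mathcal F)[a]$. This is impossible because $i^*\Sigma^\infty\mathcal Y$ is $c$-connective. ∎

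**9. Cells.** An $S^1$-spectrum is *built from* a family if, for every $N$, it lies in the closure of this family and $\mathcal N_N$ under colimits and extensions. Let $\mathcal C^w_c$ consist of the objects built from the $\mathbf G^q[c]$ with $q\ge w$. Let $\mathcal C^w_c(N)$ consist of those built from these and from $\mathcal N_N$. By checking on generators,
$$\mathcal C^w_c(N)\otimes\mathcal C^0_{c'}(N')\subset\mathcal C^w_{c+c'}\big(\min(N+c',\,N'+c,\,N+N')\big).\tag{9.1}$$
Evaluation at an admissible $U$ commutes with colimits. Hence, by Lemma 8(b), if $\mathbf G^q(U)$ is $b$-connective for all $q\ge3$, then
$$E(U)\text{ is }(b+c)\text{-connective for every }E\in\mathcal C^3_c.\tag{9.2}$$

**Lemma 10.** *Let $\mathcal F\to\mathcal Y\to\Omega^\infty E$ be a fiber sequence of motivic spaces, with $E$ a $2$-connective $S^1$-spectrum.*

(a) *The fiber of $\Sigma^\infty\Omega^\infty E\to E$ is built from the $E^{\otimes k}$ with $k\ge2$.*

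(b) *If $\Psi$ is the fiber of $\Sigma^\infty\mathcal Y\to\Sigma^\infty\Omega^\infty E$, then the fiber of $\Sigma^\infty\mathcal F\to\Psi$ is built from the $\Sigma^\infty\mathcal F\otimes(E[-1])^{\otimes k}$ with $k\ge1$.*

*Proof.* For an ordinary $1$-connective spectrum $E$, the natural Goodwillie tower of $\Sigma^\infty\Omega^\infty E$ has layers $(E^{\otimes k})_{h\Sigma_k}$ and converges with increasing connectivity [AK02]. Sheafifying and localizing gives (a), and also its analogue for $E[-1]$.

For (b), $\mathcal Y$ is the homotopy quotient of $\mathcal F$ by $\Gamma=\Omega^\infty(E[-1])$, so $\Psi=(\Sigma^\infty\mathcal F)_{h\Gamma}$. Its bar filtration has graded pieces $\Sigma^\infty\mathcal F\otimes(\Sigma^\infty\Gamma)^{\otimes k}[k]$ for $k\ge0$. It remains to apply (a) to $E[-1]$. ∎

**Proposition 11.** *Let $\mathcal Y_0$ be a simply connected motivic space such that $\Sigma^\infty\mathcal Y_0$ is $2$-connective and lies in $\mathcal C^w_{c_0}$ with $c_0\ge2$. Define*
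$$E_k=\Sigma^\infty\mathcal Y_k,\qquad\mathcal Y_{k+1}=\operatorname{fib}(\mathcal Y_k\to\Omega^\infty E_k),\qquad c_{k+1}=2c_k-1.$$
*Then $E_k\in\mathcal C^w_{c_k}$ and $\mathcal Y_k$ is $(c_k-1)$-connective.*

*Proof.* The map $E_0\to\Sigma^\infty\Omega^\infty E_0$ is a section of the map in Lemma 10(a), so its fiber $\Psi$ lies in $\mathcal C^w_{c_1}$. We have $E_0[-1]\in\mathcal C^0_1$. Thus, if $E_1\in\mathcal C^w_{c_1}(N)$, then Lemma 10(b) and (9.1) give $E_1\in\mathcal C^w_{c_1}(N+1)$. Starting from $N=0$, we get $E_1\in\mathcal C^w_{c_1}$.

The space $\mathcal Y_1$ is connected and its $\pi_1$ is a quotient of $\pi_2E_0$. By Lemma 8(b) and (d), both $E_1$ and $\mathcal Y_1$ are $(c_1-1)$-connective. Since $c_1\ge3$, we may iterate. ∎

Let $S_r$ be the motivic localization of $\mathbb A^r\setminus0$, pointed by the last basis vector $e_r$. Then $\Sigma^\infty S_r\cong\mathbf G^r[r-1]$.

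**Lemma 12.** *Let $r\ge3$, and let $T=\operatorname{Spec}A$ with $A$ a localization of a smooth $O$-algebra.*

(a) *The space $S_r(T)$ is the simplicial set of unimodular rows $\mathrm{Um}_r(A[\Delta^\bullet])$, and this is a disjoint union of homogeneous spaces under $\mathrm{SL}_r(A[\Delta^\bullet])$.*

(b) *The sheaf $S_r$ is simply connected.*

(c) *Suppose that $T_0=\emptyset$, or that $T=T'\times\mathbb G_m\times\mathbb A^1$ and $T_0=T'\times\{(1,0),(-1,1)\}$. For $n\ge2$, the stabilization of every element of $\pi_{n-1}S_r(T,T_0)$ is, up to sign, a class $\langle v\rangle$ as in the Conventions.*

*Proof.* (a) The first assertion is affine representability [AHW18, §4.2]. The second holds because projective $A[\Delta^k]$-modules are extended from $A$, by [Lin81] and [Pop89].

(b) Let $A$ be local. By (a), $S_r(T)$ is connected and its $\pi_1$ is the cokernel of
$$\pi_1\mathrm{SL}_{r-1}(A[\Delta^\bullet])\to\pi_1\mathrm{SL}_r(A[\Delta^\bullet]).$$
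By [Sta20], $\mathrm{SL}_r(A[t])$ is generated by elementary matrices. Hence sending a Steinberg generator $x_{ab}(c)$ to the path $e_{ab}(tc)$ gives a surjection of $K_2(r,A)$ onto the target. For local $A$, this $K_2$ is generated by Dennis–Stein symbols [SD73]. These are words in $x_{12}$ and $x_{21}$, so the cokernel vanishes.

(c) By (a), the simplicial sets of rows are Kan complexes. Restriction to $T_0$ is a Kan fibration. Indeed, by (a) we may check this for $\mathrm{SL}_r$, where a simplex with one trivial vertex lifts by rescaling with the $\mathbb A^1$-coordinate.

Thus our element is a unimodular row on $T\times\Delta^{n-1}$ that equals $e_r$ on the boundary and over $T_0$. Let $w$ be its pullback along the standard degree one map of pairs
$$(\mathbb A^{n-1},\partial)\to(\Delta^{n-1},\partial\Delta^{n-1}),\qquad t\mapsto\big(t_1,\,(1-t_1)t_2,\,\dots,\,\textstyle\prod(1-t_l)\big).$$
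We take $v=(1-t_n)w+t_ne_r$. ∎

## 3. The affine Grassmannian as a loop space

We now compare $S^1$-stable and $\mathbb P^1$-stable spheres over $O$, see Theorem 15. Bachmann [Bac19] identified the affine Grassmannian with a motivic $\mathbb G_m$-loop space, and Bachmann–Hopkins [BH26] used this model in positive characteristic. Our input is the following factorization, which holds over every ring and so may be applied to $A[\Delta^\bullet]$.

**Theorem 13** ([Čes24, Theorem 19]). *For every ring $A$, we have $\mathrm{SL}_r(A(\!(u)\!))=\mathrm{SL}_r(A[u^{\pm1}])\,\mathrm{SL}_r(A[\![u]\!])$.* ∎

**Proposition 14.** *For $r\ge4$, there is a map $\mathbf G^{r-1}[r-1]\to\Sigma^\infty\Omega S_r$ whose cofiber lies in $\mathcal C^{r-1}_{2r-2}$.*

*Proof.* We work with functors on smooth $O$-algebras $A$, and "equivalence" means motivic equivalence. Set
$$\begin{aligned}\Gamma_r&=\{g\in\mathrm{SL}_r(A[t^{\pm1}]):g(1)=1\},\\ \mathcal G_r&=\{g\in\mathrm{GL}_r(A(\!(t^{-1})\!)):\det g\in1+t^{-1}A[\![t^{-1}]\!]\},\\ \mathcal Q_r&=\mathcal G_r/\mathrm{SL}_r(A[t]).\end{aligned}$$

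*Step 1: the loop space as a quotient.* By Theorem 13 with $u=t^{-1}$,
$$\mathrm{SL}_r(A(\!(u)\!))/\mathrm{SL}_r(A[u^{\pm1}])=\mathrm{SL}_r(A[\![u]\!])/\mathrm{SL}_r(A[u]).$$
Rescaling $u$ contracts this functor, and it also contracts $1+uA[\![u]\!]$. Therefore $\mathrm{SL}_r(A[t^{\pm1}])\to\mathcal G_r$ becomes a weak equivalence on $A[\Delta^\bullet]$, and $\Gamma_r\to\mathcal Q_r$ is an equivalence.

Lemma 12(a) gives a principal fibration $\Gamma_{r-1}\to\Gamma_r\to\Omega S_r$ on $A[\Delta^\bullet]$, and the sheaf $\Omega S_r$ is connected by Lemma 8(c). Hence $\Omega S_r$ is equivalent to the homotopy quotient of $\mathcal Q_r$ by $\Gamma_{r-1}$, acting on the first $r-1$ rows.

We consider the $\Gamma_{r-1}$-stable subfunctors
$$\mathcal X_0\subset\mathcal X_1\subset\mathcal X\subset\mathcal Q_r.$$
In $\mathcal X$ the last row $v$ lies in $A[t]^r$. In $\mathcal X_k$, moreover, the $A$-fibers of $A[t]/(v)$ have length $\le k$.

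*Step 2: smooth models.* Let $Q^d_r$ be the Quot scheme of length $d$ quotients of $\mathcal O^r_{\mathbb A^1}$, which is smooth of relative dimension $rd$. Zariski locally, it is the quotient by $\mathrm{SL}_r(A[t])$ of the set of polynomial matrices with monic determinant of degree $d$. Let $s_a\colon Q_r^d\to Q_r^{d+1}$ multiply the $a$-th row by $t$.

The matrices with Laurent polynomial entries include into $\mathcal G_r$ by an equivalence. Indeed, finitely many simplices may be truncated at a high power of $t^{-1}$, and the linear homotopy to the truncation stays in $\mathcal G_r$. This does not change a polynomial last row. Consequently,
$$\mathcal Q_r\simeq\varinjlim_m\big(Q_r^{rm},\,s_1\cdots s_r\big),\qquad\mathcal X\simeq\varinjlim_m\big(Q_r^{(r-1)m},\,s_1\cdots s_{r-1}\big),$$
and the $\mathcal X_k$ are the colimits of the corresponding open subschemes.

The $s_a$ commute. They are also $\mathbb A^1$-homotopic, being conjugate under products of elementary matrices. Thus, on stable homotopy groups, inverting $s_1\cdots s_{r-1}$ inverts $s_r$, and $\Sigma^\infty\mathcal X_+\cong\Sigma^\infty\mathcal Q_{r+}$.

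*Step 3: the strata.* The locus $Z_k\subset Q^d_r$ where $A[t]/(v)$ is locally free of rank $k$ parametrizes a monic polynomial of degree $k$, a point of $Q^{d-k}_{r-1}$, and an element of the latter quotient. So $Z_k$ is a vector bundle over $\mathbb A^k\times Q^{d-k}_{r-1}$, and its codimension is $k(r-1)$. By induction on $r$, it is paved by affine spaces. Homotopy purity then gives
$$\Sigma^\infty(\Gamma_{r-1})_+\in\mathcal C^0_0,\qquad\Sigma^\infty(\mathcal X/\mathcal X_1)\in\mathcal C^{r-1}_{2r-2}.$$
By the bar construction, the homotopy orbits of $\Sigma^\infty(\mathcal X/\mathcal X_1)$ also lie in $\mathcal C^{r-1}_{2r-2}$. The description of $Z_0$ shows that $\Gamma_{r-1}\to\mathcal X_0$ is an equivalence, so the homotopy quotient of $\mathcal X_0$ is contractible.

For $k=1$, consider the map
$$(N,x)\mapsto\begin{pmatrix}N&0\\x&t\end{pmatrix},\qquad x\in A^{r-1}.$$
Let $\gamma\in\mathrm{SL}_{r-1}(A[t])$ act by $(N,x)\mapsto(N\gamma,x\gamma(0))$. The map then descends to a morphism from a rank $r-1$ vector bundle over $Q^{d-1}_{r-1}$ to $Z_0\cup Z_1$. The scheme-theoretic preimage of $Z_1$ is the zero section, which maps to $Z_1$ by an equivalence.

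Apply purity and pass to the colimit. Then apply Steps 1 and 2 to the coset of $\delta=\operatorname{diag}(t^{-1},1,\dots,1)$ in rank $r-1$. We find that taking $N=g\delta$ with $g\in\Gamma_{r-1}$ gives an equivariant equivalence
$$(\Gamma_{r-1})_+\wedge\mathbb A^{r-1}/(\mathbb A^{r-1}\setminus0)\ \xrightarrow{\ \sim\ }\ \mathcal X_1/\mathcal X_0.$$
So the homotopy quotient of $\mathcal X_1$ has suspension spectrum $\mathbf G^{r-1}[r-1]$, which gives the desired map. ∎

Set $\mathbb S_q=\varinjlim_m\Omega^m\mathbf G^{q+m}$, so that $\pi_b\mathbb S_q(U)=\mathbb S^{q-b,q}(U)$.

**Theorem 15.** *For $q\ge3$, the cofiber of $\mathbf G^q\to\mathbb S_q$ lies in $\mathcal C^q_2$.*

*Proof.* We first show, for all $e\ge-1$, that
$$\Omega\mathbf G^r\in\mathcal C^{r-1}_0(e)\qquad\text{for every }r\ge4.\tag{15.1}$$
For $e=-1$ this is Lemma 8(b). Assume it for some $e$. Since $\Omega$ preserves colimits, Lemma 8(b) shows that $\Omega$ carries $\mathcal C^r_c$ into $\mathcal C_c^{r-1}(c+e)$.

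By Lemmas 8(b) and 12(b), Proposition 11 applies to $\mathcal Y_0=S_r$ with $c_0=r-1$. We get fiber sequences
$$\Omega\mathcal Y_{k+1}\to\Omega\mathcal Y_k\to\Omega^\infty\Omega E_k$$
in which $\Omega E_k$ is $2$-connective and lies in $\mathcal C^{r-1}_{c_k}(c_k+e)$.

Set $\mathcal D=\mathcal C^{r-1}_{r+1}(r+1+e)$. By (9.1) and $r+e\ge3$, the class $\mathcal D$ contains $(\Omega E_k)^{\otimes2}$ and is stable under tensoring with $\Omega E_k[-1]$. So, by Lemma 10, if $\Sigma^\infty\Omega\mathcal Y_{k+1}\in\mathcal D$, then the fiber of $\Sigma^\infty\Omega\mathcal Y_k\to\Omega E_k$ lies in $\mathcal D$.

For large $k$ we have $\Sigma^\infty\Omega\mathcal Y_k\in\mathcal D$ by Lemma 8(c). For $k\ge1$ we have $\Omega E_k\in\mathcal D$, because $c_k\ge2r-3\ge r+1$. By descending induction on $k$, the fiber of $\Sigma^\infty\Omega S_r\to\Omega\mathbf G^r[r-1]$ lies in $\mathcal D$.

Together with Proposition 14, this gives a map $\beta\colon\mathbf G^{r-1}\to\Omega\mathbf G^r$, independent of $e$, with cofiber in $\mathcal C^{r-1}_2(e+2)$. Hence (15.1) holds for $e+2$, and so for all $e$. We conclude that
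$$\operatorname{cofib}(\beta)\in\mathcal C_2^{r-1}\qquad\text{and}\qquad\Omega(\mathcal C^r_c)\subset\mathcal C^{r-1}_c.$$

By Lemma 8(b), every map $\mathbf G^{r-1}\to\operatorname{cofib}(\beta)$ is null. So the unit $\mathbf G^{r-1}\to\Omega\mathbf G^r$ equals $\beta\alpha$ for an endomorphism $\alpha$. The counit shows that $\alpha\otimes\mathbf G^1$ has a left inverse. On both fibers of $O$, therefore, $\alpha$ is a unit of the Grothendieck–Witt ring, and $\alpha$ is invertible by localization.

Thus the cofiber of the unit lies in $\mathcal C^{r-1}_2$. It follows that every transition map in the colimit defining $\mathbb S_q$ has cofiber in $\mathcal C^q_2$. ∎

## 4. The stable cohomotopy of an admissible scheme

Cobordism does not detect multiples of the Hopf map $\eta$, so Theorem 6 needs two supplements. Let $\rho=[-1]$ and $h=2+\eta\rho$, so that $h\eta=0$, see [DI13]. Let $C_\rho$ and $C_h$ be the cofibers of $\rho$ and $h$, and set $C=C_\rho\otimes C_h$. For fields, vanishing results in high weights in the spirit of the next lemma appear in [BEØ20].

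**Lemma 16.** *For every $d$ there is an $n_0$ with the following property. If $T$ is a smooth affine $O$-scheme of dimension $\le d$, and $v$ is a row as in the Conventions with $r\ge n\ge n_0$, then $\langle v\rangle\otimes\mathrm{id}_C=0$.*

*Proof.* By prime avoidance, we may change $v$ by a row that vanishes on $T\times\partial\cup T_0\times\mathbb A^n$ so that its zero locus $Z$ has codimension $\ge r$. The closure $\bar Z\subset T\times(\mathbb P^1)^n$ then has dimension $\le d$. We suppress twists and shifts below.

*Step 1: long symbols on $Z$ kill $C$.* Let $F$ be a residue field of $Z$ and set $k=d+3$. In characteristic $\ne2$, the field $F(\sqrt{-1})$ has $2$-cohomological dimension $<k$. In characteristic $2$, we have $[F:F^2]<2^k$. By the Milnor conjectures ([Voe03], [OVV07], [Kat82]), $K^M_k(F)/2$ consists of multiples of $\rho$, and $I^k(F)\subset2W(F)$.

Thus a symbol $\sigma$ of length $k$ in Milnor–Witt $K$-theory satisfies
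$$\sigma\in(h,\rho,\eta)\qquad\text{and}\qquad\eta^k\sigma\in(h,\rho).$$
So symbols of length $k^2+k$ lie in $(h,\rho)$. Since $h^2$ and $\rho^2$ kill $C$, so does every symbol of length $3(k^2+k)$. By Lemma 4, every symbol in at least $m=3(k^2+k)(d+1)$ units on $Z$ kills $C$. We set $n_0=m(d+1)$.

*Step 2: the class is the trace of a symbol.* Use the coordinate $u=t/(t-1)$ on $\mathbb P^1$, so that $\mathbb A^1=\{u\ne1\}$ and its boundary is $\{u=0,\infty\}$. Extend the unit object of $\mathbb P^1\setminus\{0,1,\infty\}$ in two ways:

- to $\mathcal K$, by zero across $0,\infty$ and by direct image across $1$;
- to $\mathcal M$, by direct image across $0,\infty$ and by zero across $1$.

By purity for the three sections, $\mathcal M$ is the Verdier dual of $\mathcal K$. The pushforward of $\mathcal M$ to the base is invertible and is generated by the symbol $\lambda=[u]\colon\mathbb S\to\mathcal M$. So pairing with $\lambda$ and taking the trace identifies the pushforward of $\mathcal K$ with $\mathbb S$.

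Let $\mathcal F$ be the extension by zero of the unit object of $T\setminus T_0$. By purity again, $\mathcal F\boxtimes\mathcal K^{\boxtimes n}$ is the direct image of its restriction to $T\times\mathbb A^n$. Hence $\langle v\rangle$ is a section of it with support in $\bar Z$. We recover $\langle v\rangle$ by pairing with $\lambda^{\boxtimes n}$ and taking the trace. It therefore suffices to show that $\lambda^{\boxtimes n}\otimes\mathrm{id}_C$ vanishes on $\bar Z$.

*Step 3: vanishing on $\bar Z$.* Partition $\{1,\dots,n\}$ into $d+1$ blocks $B$ of size $\ge m$. Let $\lambda_B\colon\mathbb S\to\mathcal M_B$ be the restriction to $\bar Z$ of the product over $B$. The object $\mathcal M_B$ is the unit on $Z$, and it vanishes on the closed set $N_B=\bigcup_{a\in B}\{u_a=1\}$.

Let $\mathcal M_B'$ be obtained from the direct image of the unit under $Z\to\bar Z$ by restricting to $\bar Z\setminus N_B$ and extending by zero. There is a natural map $\mathcal M_B\to\mathcal M'_B$. The tensor product of these maps is an isomorphism, because the $N_B$ cover $\bar Z\setminus Z$.

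The map $C\to C\otimes\mathcal M'_B$ given by $\lambda_B$ vanishes off $N_B$ by Step 1, and its target vanishes on $N_B$. By Lemma 4, the product of these $d+1$ maps vanishes. ∎

**Lemma 17.** *For $R$ and $f$ as in Theorem 1, with $R$ essentially of finite type over $\mathbb Z$, the spectrum $\mathbb S[\rho^{-1}](R[\frac1f])$ is connective.*

*Proof.* By [Bac18], this is the stable cohomotopy of the real spectrum, so it depends only on the $\mathbb Q$-fiber. For $s=0$, it is connective because sheaves on the real spectrum of a local ring have no higher cohomology [Sch94, Proposition 19.2.1].

For $s>0$, set $f'=f_1\cdots f_{s-1}$. Twists by $\mathbb G_m$ are trivial after inverting $\rho$. So homotopy purity over $\mathbb Q$ exhibits our spectrum as an extension of those of $(R/f_s)[\frac1{f'}]$ and $R[\frac1{f'}]$, and we induct on $s$. ∎

**Theorem 18.** *For every admissible $U$ and every $q\ge3$, the spectrum $\mathbf G^q(U)$ is connective.*

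*Proof.* By Lemma 8(b), these spectra are uniformly bounded below. Suppose that the least degree $b$ in which one of them has nonzero homotopy is negative. By Theorem 15 and (9.2), for $q\ge3$ the spectrum $\mathbb S_q(U)$ is $b$-connective and
$$M_q:=\pi_b\mathbf G^q(U)\ \cong\ \pi_b\mathbb S_q(U).$$

*Step 1: $M_q=\eta M_{q+1}$.* By the Schubert cells of Grassmannians, the cofiber of $\mathbb S/\eta\to\mathrm{MGL}$ is obtained by colimits and extensions from spheres $S^{2k,k}$ with $k\ge2$, compare with [Hoy15, Theorem 3.8]. Its sections over $U$ in weight $q$ are therefore $(b+2)$-connective. So $M_q/\eta M_{q+1}$ injects into $\mathrm{MGL}^{q-b,q}(U)$.

Let $\xi\in M_q$, and let $z_1,\dots,z_m$ be coordinates on $\mathbb G_m^m$. By the definition of stabilization, for large $m$ the class $\xi[z_1]\cdots[z_m]$ comes from $\pi_{n-1}S_r(U\times\mathbb G_m^m)$, where $r=q+m$ and $n=r+b<r$.

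Let $R'$ be the localization of $R[z_1,\dots,z_m]$ at the origin of the closed fiber. The spectrum of $R'[\frac1{fz_1\cdots z_m}]$ is admissible. By Lemma 12(c) and Theorem 6, our class vanishes in its cobordism. Taking successive residues along $z_1=0,\dots,z_m=0$ shows that $\xi$ vanishes in $\mathrm{MGL}^{q-b,q}(U)$.

This proves Step 1. In particular, $hM_q=0$.

*Step 2: $\rho\colon M_{r-1}\to M_r$ is injective for large $r$.* Suppose that $\rho\xi=0$. The class $\xi$ and this relation descend to a smooth affine model $U'$ of $U$ whose dimension is bounded independently of $r$ and $\xi$. Set
$$T=U'\times\mathbb G_m\times\mathbb A^1,\qquad T_0=U'\times\{(1,0),(-1,1)\},$$
so that $T/T_0\simeq U'_+\wedge C_\rho$. Then $\xi[z]$ lifts to a class $\tilde\xi\in\pi_b\mathbf G^r(T,T_0)$.

By Proposition 11, the fiber of $S_r\to\Omega^\infty(\mathbf G^r[r-1])$ is $(2r-4)$-connective. For large $r$, therefore, $\tilde\xi$ comes from $\pi_{r+b-1}S_r(T,T_0)$. By Lemmas 12(c) and 16, in $\mathrm{SH}(O)$ we have $\tilde\xi\otimes\mathrm{id}_{C_\rho}\otimes\mathrm{id}_{C_h}=0$.

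For a dualizable $K$, a map $X\otimes K\to X'$ that vanishes after tensoring with $K$ is zero, by the triangle identity. Hence $\tilde\xi\otimes\mathrm{id}_{C_h}=0$, so $\tilde\xi$ is divisible by $h$. Restricting to $U_+\wedge\mathbb G_m$ gives $\xi\in hM_{r-1}=0$.

*Step 3.* By Lemma 17, the colimit of the $M_r$ along $\rho$ vanishes. By Step 2, $M_r=0$ for large $r$. By Step 1, $M_q=0$ for all $q\ge3$, which contradicts the choice of $b$. ∎

## 5. Projective modules on the complement of a divisor

It remains to return to unimodular rows and to remove the admissibility assumption.

**Proposition 19.** *Over an admissible $U$, every unimodular row of length $r\ge3$ is a row of an invertible matrix.*

*Proof.* Local rings of smooth $O$-schemes are admissible, so Theorem 18 shows that the sheaf $\mathbf G^r$ is connective. Thus Proposition 11 applies to $\mathcal Y_0=S_r$, even for $r=3$.

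By Theorem 18 and (9.2), we have $\pi_0E_k(U)=0$ for all $k$. So every map $\pi_0\mathcal Y_{k+1}(U)\to\pi_0\mathcal Y_k(U)$ is surjective. For large $k$, the space $\mathcal Y_k(U)$ is connected, because the connectivity of $\mathcal Y_k$ tends to infinity. Hence $S_r(U)$ is connected, and Lemma 12(a) gives the claim. ∎

*Proof of Theorem 1.* We may assume that $s\ge1$. Since $R$ is regular, $K_0(R)\to K_0(R[\frac1f])$ is surjective, so finite projective $R[\frac1f]$-modules are stably free. It therefore suffices to complete every unimodular row $v$. This is automatic for rows of length $\le2$.

By Popescu [Pop19], $R$ is a filtered colimit of regular local rings essentially of finite type over $\mathbb Z$. We may take the maps to be local, and then elements that map to $f_1,\dots,f_s$ are again part of a regular system of parameters. We may thus assume that
$$R=A/(\phi_1,\dots,\phi_c),$$
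where $A$ is a local ring of an affine space over $\mathbb Z$, and the $\phi_a$ together with lifts of the $f_l$ are part of a regular system of parameters of $A$. Choose $p$ so that $A$ is an $O$-algebra.

After scaling $v$ by a power of $f$, lift it to $A$ and write
$$\textstyle\sum v_lw_l=f^m+\sum g_a\phi_a\qquad\text{with }m\ge1.$$
We use a dilatation, as in Néron desingularization. Let $R'$ be the localization of
$$A[y_1,\dots,y_c]/(\phi_1-y_1f^m,\ \dots,\ \phi_c-y_cf^m)$$
at the ideal generated by $\mathfrak m_A$ and the $y_a$. Each $y_af^m$ lies in the square of this ideal. So $R'$ is regular, and $f_1,\dots,f_s$ are part of a regular system of parameters of $R'$.

The ring $R'[\frac1f]$ is a localization of $A$, so its spectrum is admissible. Over it, $v$ is unimodular, because $\sum v_lw_l=f^m(1+\sum g_ay_a)$. By Proposition 19, $v$ is completable over $R'[\frac1f]$. Setting all $y_a=0$ completes it over $R[\frac1f]$. ∎

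We record the consequences for loop rings and polynomial rings. The implication to (b), the Bass–Quillen conjecture, is Quillen's [Qui76].

**Corollary 20.**

(a) *For a regular local ring $A$, every finite projective module over $A(\!(t)\!)$ or over $A[t,t^{-1}]$ is free.*

(b) *For a regular Noetherian ring $A$, every finite projective $A[t_1,\dots,t_n]$-module is extended from $A$.*

(c) *For $R$ and $f$ as in Theorem 1, every torsor over $R[\frac1f]$ under $\mathrm{GL}_n$, $\mathrm{SL}_n$, or $\mathrm{Sp}_{2n}$ is trivial.*

*Proof.* For (b), induction on $n$ and Quillen patching reduce us to $n=1$ and local $A$. Apply Theorem 1 to the local ring of $\mathbb P^1_A$ at the closed point of the section at infinity. It shows that the module becomes free after inverting a monic polynomial, so the module is free by Horrocks' theorem [Lam06, Chapter IV].

For (a), the case of $A(\!(t)\!)$ is Theorem 1 for $R=A[\![t]\!]$. A projective $A[t,t^{-1}]$-module extends across $t=0$ by Theorem 1 for $R=A[t]_{(\mathfrak m_A,t)}$, so (b) applies.

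For (c), every unit is a determinant, which handles $\mathrm{SL}_n$. A nonzero symplectic module is free, so it has a unimodular element and splits off a hyperbolic plane, and we induct on the rank. ∎

**Remark 21.** Corollary 20(c) contains the Nisnevich conjecture for these three families of groups. We do not prove that conjecture for other totally isotropic groups. Our reduction to spheres uses stable freeness and unimodular rows, and these have no direct counterpart for a general reductive group.

## References

[ABH23] A. Asok, T. Bachmann, M. J. Hopkins, *On $\mathbb P^1$-stabilization in unstable motivic homotopy theory*, arXiv:2306.04631.

[AHW18] A. Asok, M. Hoyois, M. Wendt, *Affine representability results in $\mathbb A^1$-homotopy theory, II*, Geom. Topol. 22 (2018).

[AK02] S. Ahearn, N. Kuhn, *Product and other fine structure in polynomial resolutions of mapping spaces*, Algebr. Geom. Topol. 2 (2002).

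[Bac18] T. Bachmann, *Motivic and real étale stable homotopy theory*, Compos. Math. 154 (2018).

[Bac19] T. Bachmann, *Affine Grassmannians in $\mathbb A^1$-homotopy theory*, Selecta Math. 25 (2019).

[BEØ20] T. Bachmann, E. Elmanto, P. A. Østvær, *Stable motivic invariants are eventually étale local*, arXiv:2003.04006.

[BH26] T. Bachmann, M. J. Hopkins, *Motivic Eilenberg–Mac Lane spaces at the characteristic*, arXiv:2611.02320.

[BR83] S. M. Bhatwadekar, R. A. Rao, *On a question of Quillen*, Trans. Amer. Math. Soc. 279 (1983).

[CD19] D.-C. Cisinski, F. Déglise, *Triangulated categories of mixed motives*, Springer, 2019.

[Čes22] K. Česnavičius, *Problems about torsors over regular rings*, Acta Math. Vietnam. 47 (2022).

[Čes24] K. Česnavičius, *The affine Grassmannian as a presheaf quotient*, arXiv:2401.04314.

[Dég18] F. Déglise, *Bivariant theories in motivic stable homotopy*, Doc. Math. 23 (2018).

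[DI13] D. Dugger, D. Isaksen, *Motivic Hopf elements and relations*, New York J. Math. 19 (2013).

[Fel26] N. Feld, *Finite-coefficient Gersten injectivity fails in ramified mixed characteristic*, arXiv:2608.05005.

[Gab81] O. Gabber, *Some theorems on Azumaya algebras*, Lecture Notes in Math. 844, 1981.

[HK20] A. Hogadi, G. Kulkarni, *Gabber's presentation lemma for finite fields*, J. reine angew. Math. 759 (2020).

[Hoy15] M. Hoyois, *From algebraic cobordism to motivic cohomology*, J. reine angew. Math. 702 (2015).

[Kat82] K. Kato, *Symmetric bilinear forms, quadratic forms and Milnor $K$-theory in characteristic two*, Invent. Math. 66 (1982).

[KV24] J. Kollár, C. Voisin, *Flat pushforwards of Chern classes and the smoothability of cycles below the middle dimension*, Ann. of Math. 200 (2024).

[Lam06] T. Y. Lam, *Serre's problem on projective modules*, Springer, 2006.

[Li26] Y. Li, *Quillen's local parameter conjecture in dimension four*, arXiv:2610.13469.

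[Lin81] H. Lindel, *On the Bass–Quillen conjecture concerning projective modules over polynomial rings*, Invent. Math. 65 (1981).

[Mac36] S. MacLane, *A construction for absolute values in polynomial rings*, Trans. Amer. Math. Soc. 40 (1936).

[Mor05] F. Morel, *The stable $\mathbb A^1$-connectivity theorems*, K-Theory 35 (2005).

[Mor12] F. Morel, *$\mathbb A^1$-algebraic topology over a field*, Lecture Notes in Math. 2052, 2012.

[MV99] F. Morel, V. Voevodsky, *$\mathbb A^1$-homotopy theory of schemes*, Publ. Math. IHÉS 90 (1999).

[OVV07] D. Orlov, A. Vishik, V. Voevodsky, *An exact sequence for $K^M_*/2$ with applications to quadratic forms*, Ann. of Math. 165 (2007).

[Pop89] D. Popescu, *Polynomial rings and their projective modules*, Nagoya Math. J. 113 (1989).

[Pop19] D. Popescu, *On a question of Swan*, with an appendix by K. Česnavičius, Algebr. Geom. 6 (2019).

[PP16] I. Panin, K. Pimenov, *A variant of the Levine–Morel moving lemma*, J. Math. Sci. 219 (2016).

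[Qui76] D. Quillen, *Projective modules over polynomial rings*, Invent. Math. 36 (1976).

[Rao85] R. A. Rao, *On projective $R_{f_1\cdots f_t}$-modules*, Amer. J. Math. 107 (1985).

[Sch94] C. Scheiderer, *Real and étale cohomology*, Lecture Notes in Math. 1588, 1994.

[SD73] M. R. Stein, R. K. Dennis, *$K_2$ of radical ideals and semi-local rings revisited*, Lecture Notes in Math. 342, 1973.

[SS18] J. Schmidt, F. Strunk, *Stable $\mathbb A^1$-connectivity over Dedekind schemes*, Ann. K-Theory 3 (2018).

[Sta20] A. Stavrova, *Chevalley groups of polynomial rings over Dedekind domains*, J. Group Theory 23 (2020).

[Tev07] J. Tevelev, *Compactifications of subvarieties of tori*, Amer. J. Math. 129 (2007).

[Tur26] A. Tursunbaev, *The Colliot-Thélène conjecture on the isotropy of quadratic forms*, arXiv:2612.04284.

[Voe03] V. Voevodsky, *Motivic cohomology with $\mathbb Z/2$-coefficients*, Publ. Math. IHÉS 98 (2003).
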